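\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Mbar}{\overline M}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\sExt}{\mathcal Ext}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Tautological relations for curves with planar singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Janda proved Pixton's generalized Faber--Zagier relations in the
  Chow rings of Hassett's spaces of weighted pointed nodal curves. We
  extend the relations, in the same range of degrees, to reduced curves
  with arbitrary planar singularities and any number of components, and
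  to arbitrary effective divisors in families of surfaces.

  All singularities contribute through a single power series, the
  partition function of the cubic $\beta$-ensemble. Its values at a
  smooth point and at a cusp are the Faber--Zagier series $A$ and $-B$.
  Its values at a node give Pixton's edge terms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of planar curves}

\subsubsection{Definition}

We work over $\mathbb C$ and with rational Chow groups. A curve is
\emph{planar} if it embeds locally in a smooth surface. Let
$\pi: \CC \to M$ be a flat projective family of reduced planar curves
of arithmetic genus $g$. We call $\pi$ \emph{locally versal} if $M$ is
smooth and, at every point, the map from $M$ to the product of the
miniversal deformation spaces of the singularities of the fiber is
smooth. The base may be a quasi-projective variety, or the quotient
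stack of one by a linearized action of a linear algebraic group. The
second case reduces to the first by approximation \cite{EG}.

Examples are the universal curves over Hassett's spaces
$\Mbar_{g,\mathbf w}$ \cite{Ha} and over the stacks of cuspidal and
tacnodal curves in the Hassett--Keel program \cite{AFSW}. Every reduced
projective planar curve occurs in such a family.

The role of the boundary strata is played by the space
\begin{equation*}
  \xi: \Mt \to M
\end{equation*}
of pairs of flat subschemes $\CC_+, \CC_- \subseteq \CC$ whose fibers
are complementary unions of irreducible components, possibly empty. We
call the signs \emph{colors}. The intersection $W = \CC_+ \cap \CC_-$
is finite and flat over $\Mt$, of degree $|W|$. We will see that $\Mt$
is smooth and that $\xi$ is finite of codimension $|W|$.

\subsubsection{Tautological classes}

Let $\psi_\pm = c_1(\omega_{\CC_\pm/\Mt})$, and let
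$\Sigma_\pm \subset \CC_\pm$ be the relative singular scheme. On
$\Sigma_\pm$ we write $a, b$ for the Chern roots of the rank two bundle
$\Omega_{\CC_\pm/\Mt}|_{\Sigma_\pm}$, and on $W$ for those of
$\Omega_{\CC/M}|_W$. In both cases we define $m_\pm$ by
\begin{equation*}
  \psi_\pm = a + b - m_\pm.
\end{equation*}
A polynomial or power series in $a, b, m_+, m_-$ is \emph{admissible}
if it is symmetric in $a, b$ and has the (necessarily unique) form
\begin{equation*}
  G = m_+m_-U_0 - \sum_\pm m_\pm\Big(u_\pm(\psi_\pm)
  + (a - m_\pm)(b - m_\pm)\,U_\pm(a, b, m_\pm)\Big).
\end{equation*}
For $\gamma \in A^*(\CC)$ we then define the class
\begin{equation*}
  \{G\gamma\} = \pi_*\Big(\gamma \cap \Big(U_0[W]
  + \sum_\pm \big(u_\pm(\psi_\pm)[\CC_\pm] + U_\pm[\Sigma_\pm]\big)\Big)\Big)
  \in A^*(\Mt),
\end{equation*}
of degree $\deg G + \deg\gamma - 2$. For $\gamma = 1$ the terms $u_\pm$
give $\kappa$-classes. If $\CC$ lies in a smooth projective family of
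surfaces $p: X \to M$ and $\gamma$ comes from $X$, then simply
\begin{equation}
  \label{eq:bracket}
  \{G\gamma\} = p_*\big(G(a, b, -[\CC_+], -[\CC_-])\,\gamma\big),
\end{equation}
with $a, b$ the Chern roots of $\Omega_p$. Indeed
$(a - m_\pm)(b - m_\pm)$ is the Euler class of $\Omega_p(\CC_\pm)$.

\subsection{Formulation of the relations}

The relations of Faber and Zagier (FZ) are built from
\begin{equation*}
  A(t) = \sum_{i \ge 0} \frac{(6i)!}{(3i)!(2i)!}\Big(\frac t{72}\Big)^i, \qquad
  B(t) = \sum_{i \ge 0} \frac{(6i)!}{(3i)!(2i)!}\frac{6i + 1}{6i - 1}\Big(\frac t{72}\Big)^i.
\end{equation*}
We replace them by a series in four variables. Fix integers
$\beta \ge 1$ and $N_\pm \ge 0$, put $N = N_+ + N_-$, and choose signs
$\zeta_1, \dotsc, \zeta_N$ of which $N_+$ are positive. Let $I(w, t)$
be the formal stationary phase expansion of
\begin{equation*}
  \int \prod_{i < j}(x_i - x_j)^{2\beta}
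  \prod_{i = 1}^N \exp\Big(-\frac 1t\Big(\frac{x_i^3}3 - \frac{wx_i}4\Big)\Big)\,\mathrm dx_i
\end{equation*}
at $x_i = \zeta_i\sqrt w/2$. At $w = 1$ its normalized form
$\ZZ_{\beta, N_+, N_-}(t) \in 1 + t\QQ[\![t]\!]$ is
\begin{equation*}
  \Big\langle \prod_{i < j}\Big(\frac{\zeta_i - \zeta_j}2 + y_i - y_j\Big)^{2\beta}
  \exp\Big(-\sum_i \frac{y_i^3}{3t}\Big)\Big\rangle
\end{equation*}
divided by its leading term, where the $y_i$ are independent formal
Gaussian variables of variance $\zeta_it$.

\begin{prop}
  \label{prop:F}
  There is a unique power series $F = \sum_{k \ge 3} F_k$ in
  $a, b, m_+, m_-$, with $F_k$ homogeneous of degree $k$, such that
  $\ZZ = \exp(F/ab)$ satisfies
  \begin{equation*}
    \ZZ(a, b, N_+a, N_-a) = \ZZ_{\beta, N_+, N_-}(b) \quad\text{for } a = -\beta b
  \end{equation*}
  and all $\beta, N_+, N_-$. It is admissible.
\end{prop}

For instance $\ZZ(a, b, a, 0) = A(b)$, and Gaussian integration by
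parts gives
\begin{equation*}
  F_3 = \sum_\pm \pm\frac{m_\pm}6\big(5\psi_\pm^2 - (a - m_\pm)(b - m_\pm)\big)
  - 5m_+m_-(m_+ - m_-).
\end{equation*}
Rescaling the $x_i$ shows that, for the same values of the variables,
$ab\log I(w, b)$ differs by a term independent of $w$ from the
admissible series
\begin{align*}
  \mathbf F(w) &= \frac{m_+ - m_-}{12}(w^{3/2} - 1) + \frac\Lambda2\log w
  + \sum_{k \ge 3} w^{3 - 3k/2}F_k, \\
  \Lambda &= -\tfrac12(m_+\psi_+ + m_-\psi_-) - 2m_+m_-.
\end{align*}

\begin{thm}
  \label{thm:reduced}
  Let $\pi: \CC \to M$ be a locally versal family of reduced planar
  curves of arithmetic genus $g$, and let $\gamma_i \in A^{k_i}(\CC)$
  for $1 \le i \le n$. If
  \begin{equation}
    \label{eq:range}
    3r \ge g + 1 + \sum_{i = 1}^n (3k_i - 2),
  \end{equation}
  then the class
  \begin{equation}
    \label{eq:rel}
    \xi_*\Big[(-1)^{\chi(\OO_{\CC_-})}
    \exp\Big\{\mathbf F\Big(1 + 8\sum_{i = 1}^n p_i\gamma_i\Big)\Big\}
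    \cap [\Mt]\Big]_{p_1 \dotsm p_n}
  \end{equation}
  has zero component in $A^r(M)$.
\end{thm}

The outer bracket extracts the coefficient of $p_1 \dotsm p_n$. The
same formula holds for non-reduced curves, provided that they lie on a
surface and that we use virtual classes.

\begin{thm}
  \label{thm:surface}
  Let $p: X \to M_0$ be a smooth projective family of surfaces over a
  smooth quasi-projective variety, and let $\gamma_i \in A^{k_i}(X)$.
  Let $M$ be a connected component of the scheme of relative effective
  divisors, whose members have $\chi(\OO) = 1 - g$. Let $\Mt$ be the
  scheme of pairs $(\CC_+, \CC_-)$ of effective divisors with sum in
  $M$. Define the bracket by \eqref{eq:bracket}, and replace $[\Mt]$ in
  \eqref{eq:rel} by $[\Mt]^{vir}$. Then the component of \eqref{eq:rel}
  in $A_{\operatorname{vdim} M - r}(M)$ vanishes whenever
  \eqref{eq:range} holds.
\end{thm}

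Here a scheme of divisors carries the obstruction theory of \cite{DKO},
with relative virtual tangent bundle $Rp_*\OO_\CC(\CC)$, and $\Mt$
carries the product of two of these. For plane curves, for example, the
virtual classes are the fundamental classes.

On $M_g$ the FZ relations were proved by Pandharipande and Pixton
\cite{PP}. Pixton \cite{Pi} conjectured their extension to nodal
curves, which was proved in cohomology in \cite{PPZ} and in Chow by
Janda \cite{J1, J2}. The main result of \cite{J1}, its Proposition~1,
is the case of Theorem~\ref{thm:reduced} in which
$M = \Mbar_{g,\mathbf w}$ and the $\gamma_i$ are classes of markings.
By excision a relation on the nodal locus extends to $M$ after adding
some class supported on the other fibers. Theorem~\ref{thm:reduced}
provides a tautological extension, with one formula for all
singularity types.

We follow the stable quotient method of \cite{MOP, PP, J1}, but allow
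torsion-free sheaves instead of bubbling. Related moduli spaces on
surfaces appear in \cite{OP}, and are used to produce Chow relations in
\cite{OAI}. Our treatment of Hilbert schemes adapts the universality
arguments of \cite{EGL, Li, Re} to curves which have no ambient
surface. That sums over partitions of the kind met here are related to
$\beta$-ensembles is a known idea; see \cite{DV, BGG}.

\subsection{Plan of the paper}

Sections~\ref{sec:sq} and \ref{sec:loc} construct the moduli spaces and
write down the localization formula. In Section~\ref{sec:sums} we push
it forward along the Hilbert schemes of points.
Section~\ref{sec:eval} extracts the extremal relations and proves
Proposition~\ref{prop:F} and Theorem~\ref{thm:reduced}.
Section~\ref{sec:nodal} specializes to nodes and cusps, and
Section~\ref{sec:surface} proves Theorem~\ref{thm:surface}.

\section{Moduli spaces of quotients}
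\label{sec:sq}

Until Section~\ref{sec:surface} the family $\pi$ is as in
Theorem~\ref{thm:reduced}. In the proof of that theorem we take $M$ to
be a quasi-projective variety.

\subsection{Deformations}

Let $\mathfrak P \to M$ be the stack of torsion-free sheaves of rank
one on every component. Let $\mathfrak H$ be the stack of finite
schemes, and put
\begin{equation*}
  H = H_{d_+, d_-} = \CC_+^{[d_+]} \times_{\Mt} \CC_-^{[d_-]},
\end{equation*}
a product of relative Hilbert schemes with universal subschemes
$Z_\pm$.

\begin{lem}
  \label{lem:def}
  The spaces $\CC$, $\Mt$, $\CC_\pm$, $\mathfrak P$ and $H$ are smooth,
  with $\dim\Mt = \dim M - |W|$ and $\dim\mathfrak P = \dim M + g - 1$.
  The general fibers of $\CC_\pm \to \Mt$ are smooth. The map
  $H \to \mathfrak H \times \mathfrak H$ is smooth. The map $H \to \Mt$
  is flat, and configurations of distinct smooth points are dense in
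  each of its fibers.
\end{lem}
\begin{proof}
  Deformations of a pair consisting of a curve and a torsion-free sheaf
  are formally smooth over the deformations of its germs at the
  singular points \cite{FGS}. The other data are local by nature. By
  local versality we may therefore argue with a germ $f = 0$ in the
  plane.

  A point of $\Mt$ is a factorization $f = f_+f_-$, and the factors can
  be deformed freely. A general deformation makes them smooth and
  transversal, and $|W|$ nodes impose $|W|$ conditions on $M$. A point
  of $\mathfrak P$ is the cokernel of a square matrix with determinant
  $f$. The matrix can be deformed freely, and a general deformation is
  a line bundle on a smooth curve. Given an infinitesimal lift of the
  abstract scheme $Z_\pm$, we can lift its embedding in the plane and
  then, by flatness, lift $f_\pm$ to its ideal. So
  $H \to \mathfrak H^2$ is smooth. Finite subschemes of the plane are
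  unobstructed, so $H$ is smooth, and in particular so are $\CC_\pm$
  and $\CC$. The last assertion holds for all families of reduced
  planar curves \cite{AIK, BGS}.
\end{proof}

\subsection{Construction}

Let $Q_d \to M$ parametrize maps $\OO \otimes \mathbb C^2 \to L$ with
finite cokernel, where $L \in \mathfrak P$ and $\chi(L) = d + 1 - g$.
Planar curves are Gorenstein, so dualizing is an involution on flat
families of torsion-free sheaves. It identifies $Q_d$ with the part of
a Quot scheme of $\OO_\CC^2$ where the quotient has rank one on every
component. This condition is open and closed, because the kernel is
locally free at the smooth points of the fibers. Hence
$\nu: Q_d \to M$ is projective.

Over $\mathfrak P$, the space $Q_d$ is open in the space of sections of
$L^{\oplus2}$, which is locally the zero scheme of a section of one
vector bundle on the total space of another. As $\mathfrak P$ is
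smooth, $Q_d$ has a perfect obstruction theory with
\begin{equation*}
  T^{vir} = T_{\mathfrak P} + R\pi_*L \otimes (\mathbb C^2)^\vee,
  \qquad \operatorname{vdim} Q_d = \dim M + 2d + 1 - g.
\end{equation*}
Let $\mathbb C^*$ act on $\mathbb C^2$ with equivariant Chern roots
$\pm s/2$. All of the above is equivariant.

For $\gamma \in A^k(\CC)$ choose $\theta \in K^0(\CC)_\QQ$ with
$\ch\theta = \gamma$, and define the equivariant class
\begin{equation*}
  \tau(\gamma) = \ch_k\big(R\pi_*((L - \OO_\CC) \otimes \theta)\big)
\end{equation*}
on $Q_d$. From now on $\gamma = \sum p_i\gamma_i$ with $p_i^2 = 0$, and
$\tau$ is extended linearly.

\section{Localization}
\label{sec:loc}

\subsection{Fixed loci}

On $H$ put $L_\pm = \mathcal Hom_{\CC_\pm}(I_{Z_\pm}, \OO_{\CC_\pm})$.
There are exact sequences
\begin{equation}
  \label{eq:LR}
  0 \to \OO_{\CC_\pm} \to L_\pm \to R_\pm \to 0, \qquad
  \pi_*R_\pm = \big(\pi_*(\omega_{\CC_\pm}|_{Z_\pm})\big)^\vee.
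\end{equation}

\begin{lem}
  \label{lem:fixed}
  The fixed scheme of $Q_d$ is the union of the components of the
  $H_{d_+, d_-}$ on which $d_+ + d_- + |W| = d$. Its virtual class is
  its fundamental class. The virtual normal bundle is the sum of
  \begin{equation*}
    \NN_\pm = R\pi_*L_\pm + \pi_*\sExt^1_\CC(L_\mp, L_\pm)
  \end{equation*}
  with weights $\pm s$. The second summand is a vector bundle of rank
  $|W|$ which commutes with base change.
\end{lem}
\begin{proof}
  A fixed family is a direct sum of two maps $\OO \to L_\pm$. Embed
  $\CC$ locally in a smooth family of surfaces $X$, with equation $f$.
  Then $L_\pm$ is the cokernel of a square matrix, with determinant
  $f_\pm$ say. Away from the singular points of the fibers $L$ is a
  line bundle on $\CC$, so $(f_+f_-) = (f)$ there. These points have
  codimension two in the fibers of $X$, so the equality holds
  everywhere. Likewise $(f_\pm)$ is the annihilator of $L_\pm$, since
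  $\OO_X/f_\pm$ has no sections supported at these points. We obtain a
  point of $\Mt$.

  On a family of Gorenstein curves, duality identifies pure sheaves
  having a section of finite cokernel with finite subschemes
  \cite[Appendix~B]{PT}. This gives the fixed scheme. The degree
  follows from $\OO_{\CC_+} + \OO_{\CC_-} = \OO_\CC + \OO_W$.

  Since $\mathcal Hom(L_\mp, L_\pm) = 0$, we have
  $\sExt^1_\CC(L_\mp, L_\pm) = \sExt^1_X(L_\mp, L_\pm)$. This sheaf is
  the cokernel of the transposed matrix of $L_\mp$ acting on copies of
  $L_\pm$. That map is injective on fibers. So its cokernel is flat,
  commutes with base change, and has the length of $\OO_X/(f_+, f_-)$.

  The endomorphisms of $L$ and the tangent space of $M$ have weight
  zero. The moving part of $T_{\mathfrak P}$ therefore consists of the
  two $\Ext^1(L_\mp, L_\pm)$, which gives $\NN_\pm$. The fixed part of
  $T^{vir}$ then has rank $\dim M - |W| + d_+ + d_-$. This is the
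  dimension of the smooth space $H$.
\end{proof}

In particular $\Mt = H_{0,0}$ is proper over $M$, and hence finite.

\subsection{The formula}

On $H$ we have
\begin{equation*}
  L - \OO_\CC = \sum_\pm (e^{\pm s/2} - 1)L_\pm + R_+ + R_- + \OO_W.
\end{equation*}
By Riemann--Roch for singular schemes \cite[Theorem~18.3]{Fu}, each
summand contributes to $\tau(\gamma)$ only through its fundamental
cycle:
\begin{equation}
  \label{eq:tau}
  \tau(\gamma)|_H = \pi_*\Big(\gamma \cap
  \big(\tfrac s2[\CC_+] - \tfrac s2[\CC_-] + [W] + [Z_+] + [Z_-]\big)\Big).
\end{equation}
Write $\NN = \NN_+ + \NN_-^\vee$, let $\NN_\emptyset$ be this class for
$d_\pm = 0$, and put $\Psi = c(\NN - \NN_\emptyset)^{-1}$. Letting
$\rho$ denote any projection to $\Mt$, we set
\begin{equation*}
  S(q) = \sum_{d_+, d_- \ge 0} q^{d_+}(-q)^{d_-}
  \rho_*\big(\Psi\, e^{\pi_*(\gamma \cap ([Z_+] + [Z_-]))} \cap [H]\big).
\end{equation*}
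At $s = 1$ the virtual localization formula \cite{GP} reads
\begin{multline}
  \label{eq:loc}
  \sum_d q^d\,\nu_*\big(e^{\tau(\gamma)} \cap [Q_d]^{vir}\big) \\
  = \xi_*\Big(\frac{(-1)^{\chi(\OO_{\CC_-})}(-q)^{|W|}}{c(\NN_\emptyset)}
  \exp\Big\{\Big(\frac{m_- - m_+}2 + m_+m_-\Big)\gamma\Big\}\,S(q)\Big).
\end{multline}
Before we set $s = 1$, the coefficient of $q^dp_1 \dotsm p_n$ on the
left lies in $A^*(M)[s]$ and has degree $\sum k_i + g - 1 - 2d$. It
vanishes for large $d$. Thus \emph{the coefficient of $p_1 \dotsm p_n$
in \eqref{eq:loc} is a polynomial in $q$.}

\section{Localization sums}
\label{sec:sums}

\subsection{The local series}

Suppose that $\CC_\pm$ is cut out in a surface $X$ by a section $f_\pm$
of a line bundle $E_\pm$. Then $\OO_{\CC_\pm} = [E_\pm^\vee \to \OO_X]$
and $R_\pm = \sExt^2_X(\OO_{Z_\pm}, E_\pm^\vee)$. By \eqref{eq:LR},
\begin{multline}
  \label{eq:ambient}
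  \NN_\pm - \NN_{\pm, \emptyset} = \pi_*R_\pm
  - R\Hom_X(\OO_{\CC_\mp}, R_\pm) \\
  - R\Hom_X(R_\mp, \OO_{\CC_\pm}) - R\Hom_X(R_\mp, R_\pm).
\end{multline}
The right side makes sense for arbitrary sections $f_\pm$ and arbitrary
finite subschemes $Z_\pm$ of $X$. So does the bundle
\begin{equation*}
  \mathbb E = \pi_*(E_+|_{Z_+}) \oplus \pi_*(E_-|_{Z_-}),
\end{equation*}
whose section $(f_+, f_-)$ vanishes where $Z_\pm \subset \CC_\pm$.

Take $X = \mathbb A^2$ with a torus action for which the coordinates
have weights $a, b$ and $c_1(E_\pm) = -m_\pm$. Define by equivariant
integration
\begin{equation*}
  \Phi(q) = \sum_{d_+, d_- \ge 0} q^{d_+}(-q)^{d_-}
  \int_{(\mathbb A^2)^{[d_+]} \times (\mathbb A^2)^{[d_-]}} e(\mathbb E)\,\Psi,
  \qquad G(q) = ab\log\Phi(q).
\end{equation*}

\begin{prop}
  \label{prop:exp}
  The coefficients of $G(q)$ are admissible power series, and
  $S(q) = \exp\{G(qe^\gamma)\}$.
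\end{prop}

The proof occupies the rest of this section.

\subsection{Connected parts}
\label{sec:conn}

For a colored finite set $I = I_+ \sqcup I_-$ put
$H_I = H_{|I_+|, |I_-|}$. Let $Y_I$ be the closure in
$\prod_{J \subseteq I} H_J$ of the locus of distinct points
$(z_i)_{i \in I}$. A subscript $J$ denotes pull-back from $H_J$. On
$Y_I$ the subschemes $Z_{\pm, J}$ are nested, and adding $j$ to $J$
changes them only at $z_j$. Put
\begin{equation*}
  \Psi_I^c = \sum_{P \vdash I} (-1)^{|P| - 1}(|P| - 1)!\prod_{J \in P}\Psi_J,
\end{equation*}
where $P$ runs over set partitions. By the last assertion of
Lemma~\ref{lem:def}, the map from $Y_I$ to the fiber product over $\Mt$
of the $H_J$, $J \in P$, has degree $\prod_J |J_+|!\,|J_-|!$ over every
component. The exponential formula gives
\begin{equation}
  \label{eq:log}
  \log S(q) = \sum_{(d_+, d_-) \ne 0} \frac{q^{d_+}(-q)^{d_-}}{d_+!\,d_-!}
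  \rho_*\big(e^{\sum_i \gamma(z_i)}\,\Psi_I^c \cap [Y_I]\big),
  \qquad |I_\pm| = d_\pm.
\end{equation}

By M\"obius inversion,
\begin{equation*}
  \NN_I - \NN_\emptyset = \sum_{\emptyset \ne J \subseteq I}\
  \sum_{J' \subseteq J} (-1)^{|J \setminus J'|}\NN_{J'}.
\end{equation*}
The inclusions of subschemes arrange the bundles $\pi_*R_{\pm, J'}$,
for $J' \subseteq J$, in a commutative cube. The same holds for the
bundles $\pi_*\sExt^1(L_{\mp, J'}, L_{\pm, J'})$. Up to signs and
duals, the inner sum above is the sum of the total complexes of these
four cubes.

Each fiber of a cube is a direct sum over the points $z$ of the curve.
If $z_j \ne z$, the arrows in direction $j$ are isomorphisms on the
summand at $z$, which is therefore acyclic. So all four complexes are
exact unless the $z_j$, $j \in J$, coincide. The first two are exact
everywhere if $J$ has both colors. The last two are exact unless the
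common point lies in $W$.

Using localized Chern characters \cite[Section~18.1]{Fu} we can thus
write
\begin{equation*}
  \Psi_I = \exp\sum_{\emptyset \ne J \subseteq I}(\alpha_J + \alpha'_J),
\end{equation*}
where $\alpha_J$ comes from the first two complexes, $\alpha'_J$ comes
from the last two, and both have the stated supports. Then $\Psi_I^c$
is the sum of those terms of the exponential whose index sets $J$
connect $I$. All of them are supported where all points coincide. Cap
them with $[Y_I]$ and push forward to the common point. The terms
without a factor $\alpha'$ occur only if $I$ has one color, and give a
class $\phi_I \in A_*(\CC_\pm)$. The other terms give a class
$\phi'_I \in A_*(W)$. The push-forward in \eqref{eq:log} equals
\begin{equation}
  \label{eq:phi}
  \pi_*\big(e^{|I|\gamma} \cap (\phi_I + \phi'_I)\big).
\end{equation}

\subsection{Universality}

\begin{lem}
  \label{lem:univ}
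  There are polynomials $u$, $U$ and $U_0$, depending only on the
  colored set $I$ and symmetric in $a, b$, such that
  \begin{equation*}
    \phi_I = u(\psi_\pm)[\CC_\pm] + U(a, b, m_\pm)[\Sigma_\pm], \qquad
    \phi'_I = U_0(a, b, m_+, m_-)[W].
  \end{equation*}
\end{lem}
\begin{proof}
  Pick an element $1 \in I$, of color $+$ say, and regard $Y_I$ as a
  scheme over $V = \CC_+$ by means of $z_1$. The pulled back curve
  $\CC \subset \mathbb P^h \times V$ has a tautological section
  $\sigma$, and only a neighborhood of $\sigma$ matters. By Jouanolou's
  trick we may replace $V$ by an affine bundle whose total space is
  affine. For $\phi'_I$ we may also pass to an affine \'etale
  neighborhood of $W$.

  \emph{Step 1: coordinates.} We find vector bundles $T$, $E_\pm$ on
  $V$, a smooth $V$-scheme $X$ containing the curve near $\sigma$, an
  \'etale map $X \to T$ sending $\sigma$ to zero, and maps
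  $f_\pm: X \to E_\pm$ cutting out $\CC_\pm$ regularly.

  For $\phi_I$ only $\CC_+$ is needed. Let $X$ be an affine
  neighborhood of $\sigma$ in $\mathbb P^h \times V$. Let $T$ and $E_+$
  be the restrictions to $\sigma$ of $T_{X/V}$ and of the normal bundle
  of $\CC_+$. Their duals are projective modules, so they lift to the
  ideals of $\sigma$ and of $\CC_+$. After shrinking $X$ the lifts have
  the required properties.

  For $\phi'_I$ we first cut $X$ down to a surface. Along $W$ the map
  from the conormal bundle of $\CC$ to $\Omega_{X/V}$ has a line
  subbundle as kernel. A complement extends to an \'etale neighborhood
  of $W$ in $V$, because Grassmann bundles are smooth. Lifting it to the
  ideal of $\CC$ gives equations of a surface which is smooth near
  $\sigma$ and contains $\CC$. We replace $X$ by this surface and lift
  as before, with $E_\pm = \sigma^*\OO_X(\CC_\pm)$. On $W$ the Chern
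  roots of $T^\vee$ and $E_\pm^\vee$ are $a, b$ and $m_\pm$.

  \emph{Step 2: removing the equations.} Let $Y_I(X)$ be the analog of
  $Y_I$ for $X$, with $z_1 = \sigma$. Both $H_I$ and the Hilbert schemes
  of $X$ are smooth over the stacks of finite schemes, and closure
  commutes with smooth base change. So $Y_I$ is the locus in $Y_I(X)$
  where $Z_\pm \subset \CC_\pm$. It is the zero scheme of the section
  $(f_+, f_-)$ of the kernel $\mathbb E'$ of the evaluation
  $\mathbb E \to E_+$ at $z_1$. It has the expected dimension and the
  section is generically transversal. Hence $[Y_I]$ is the localized
  Euler class of $\mathbb E'$.

  By adjunction $\omega_{\CC_\pm}$ is pulled back from $V$, so the
  complexes defining $\alpha_J$ extend to $Y_I(X)$. By \eqref{eq:LR},
  those defining $\alpha'_J$ are filtered by a constant, hence acyclic,
  cube and by the cubes of the last three terms of \eqref{eq:ambient}.
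  These three are defined on $Y_I(X)$ for arbitrary $f_\pm$. On the zero
  scheme of $(f_+, f_-)$ they are exact unless the $z_j$, $j \in J$,
  coincide at a common zero of $f_+$ and $f_-$.

  We can therefore carry out the construction over
  $V \times \mathbb A^1$ with the equations
  $f_\pm(\sigma) + \lambda(f_\pm - f_\pm(\sigma))$. It gives a class on
  $V \times \mathbb A^1$, respectively on $W \times \mathbb A^1$, whose
  restrictions to $\lambda = 1$ and $\lambda = 0$ agree. At
  $\lambda = 0$ we may replace $X$ by $T$, since $Y_I(X)$ and $Y_I(T)$
  are \'etale isomorphic along the locus where all points coincide.
  Only the bundles remain, together with the section $f_-(\sigma)$ of
  $E_-$ in the case of $\phi'_I$. This section defines the Cartier
  divisor $W \subset V$. The class is thus induced from an equivariant
  class of a point, respectively of the origin in $E_-$, for the
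  structure groups of the bundles. This proves the claim for $\phi'_I$.
  It also shows that $\phi_I$ is a universal polynomial $\phi(T, E_+)$
  in Chern classes.

  \emph{Step 3: the shape of $\phi_I$.} For every bundle $R$ we have
  $\phi(T \oplus R, E_+ \oplus R) = \phi(T, E_+)$. To see this, deform
  the equation $f_+ = 0$ to the projection onto $R$, which cuts out
  $Y_I(T)$ in $Y_I(T \oplus R)$ in the expected codimension. When $T$
  has rank one, $\phi$ is a polynomial $u(\psi_+)$. In general put
  $\psi_+ = c_1(E_+) - c_1(T)$.

  The maps $T \to E_+$ of corank at most one form two orbits under
  $GL(T) \times GL(E_+)$. The class $\phi - u(\psi_+)$ vanishes on the
  open orbit, so it is the push-forward of a class $U$ on the closed
  one. The equivariant Chow ring of the closed orbit is the polynomial
  ring in the Chern classes of kernel, image and cokernel.
  Self-intersection gives
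  \begin{equation}
    \label{eq:rank2}
    \phi(\ker, \operatorname{coker}) = u(\psi_+) + (a - m_+)(b - m_+)U,
  \end{equation}
  where $-a, -b$ and $-m_+$ are the Chern roots of kernel and cokernel.
  Hence $U$ depends only on $a, b, m_+$. Finally, the differential of
  $f_+$ lies in the closed orbit exactly along $\Sigma_+$, which has the
  expected codimension two by Lemma~\ref{lem:def}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
  By \eqref{eq:log}, \eqref{eq:phi} and Lemma~\ref{lem:univ} we have
  $S(q) = \exp\{G'(qe^\gamma)\}$ for a universal admissible series
  $G'$. By Step~2 and \eqref{eq:rank2}, the coefficient of
  $q^{d_+}(-q)^{d_-}/d_+!\,d_-!$ in $G'$ is
  $ab\int e(\mathbb E)\Psi_I^c$. Here the integral is over the analog of
  $Y_I$ for $\mathbb A^2$, with $z_1$ free. So $G' = G$ follows from the
  exponential formula once we know that, for every $P \vdash I$,
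  \begin{equation*}
    \int e(\mathbb E_I)\prod_{J \in P}\Psi_J
    = \prod_{J \in P}\int e(\mathbb E_J)\Psi_J.
  \end{equation*}
  To prove this, multiply all spaces by the representation of pairs of
  polynomials $(f_+, f_-)$ of large degree. The zero scheme of the
  tautological section of $\mathbb E_I$ is then a vector bundle over
  $Y_I$. Where $f_+$ and $f_-$ are reduced, the zero scheme of
  $\bigoplus_J\mathbb E_J$ on the product of Hilbert schemes has the
  expected dimension, and distinct points are dense in it
  \cite{AIK, BGS}. There the first zero scheme maps onto the second
  with degree $\prod_J|J_+|!\,|J_-|!$. The codimension of the
  non-reduced locus tends to infinity with the degree, so the resulting
  identity of equivariant Euler classes holds everywhere.
\end{proof}

\section{Evaluation of the relations}
\label{sec:eval}

\subsection{Multiple lines}

We compute $\Phi$ for $m_\pm = N_\pm a$ and $a = -\beta b$. Put
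\begin{gather*}
  \varphi_\zeta(\ell) = \prod_{j = 1}^\ell \frac1{(\zeta/2 - jb)^2 - 1/4}, \qquad
  \Phi_\zeta(q) = \sum_{\ell \ge 0}\varphi_\zeta(\ell)q^\ell, \\
  \mathcal V(x) = \prod_{i \ne j}\prod_{k = 0}^{\beta - 1}(x_i - x_j + kb), \qquad
  D_i = \frac{\zeta_i}2 - bq_i\frac\partial{\partial q_i}, \qquad
  \mu = \beta\sum_\pm\binom{N_\pm}2.
\end{gather*}
The series $\Phi_{+1}$ is the hypergeometric series used in
\cite{PP, J1}.

\begin{lem}
  \label{lem:lines}
  There is a rational function $c(b)$, vanishing to order exactly $\mu$
  at $b = 0$, such that
  \begin{equation*}
    c(b)\,q^\mu\,\Phi(q) = \mathcal V(D_1, \dotsc, D_N)
    \prod_{i = 1}^N\Phi_{\zeta_i}(q_i)\Big|_{q_1 = \dotsb = q_N = q}.
  \end{equation*}
\end{lem}
\begin{proof}
  For either color, \eqref{eq:LR} and Serre duality give the
  K-theoretic identity
  \begin{equation}
    \label{eq:fixedpart}
    \big(\chi(L) - \chi(L, L)\big) - \big(\chi(\OO_\CC) - \chi(\OO_\CC, \OO_\CC)\big)
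    = T_{X^{[d]}} - \pi_*(E|_Z),
  \end{equation}
  since $T_{X^{[d]}} = \chi(\OO, \OO_Z) + \chi(\OO_Z, \OO) - \chi(\OO_Z, \OO_Z)$.
  Consequently a fixed point $\lambda = (\lambda^+, \lambda^-)$
  contributes $q^{|\lambda|}/e(T_\lambda - T_\emptyset)$ to $\Phi$,
  where
  \begin{equation*}
    T_\lambda = (e^{1/2} + e^{-1/2})\chi(L) - \chi(L, L), \qquad
    L = e^{1/2}L_+ + e^{-1/2}L_-.
  \end{equation*}

  Let $x, y$ be the coordinates of weights $a, b$. If $m_\pm = N_\pm a$,
  then $e(\mathbb E)$ vanishes unless $x^{N_\pm}$ lies in the ideal of
  $Z_\pm$, that is, unless $\lambda^\pm$ has at most $N_\pm$ parts. For
  such $\lambda$, no weight of $\mathbb E$ or of the tangent spaces of
  the Hilbert schemes vanishes at $a = -\beta b$. So we may make this
  substitution in the characters.

  The $\mathbb C[y]$-module $L_\pm$ is free on the monomials
  $x^{N_\pm - i}y^{-\lambda^\pm_i}$ for $1 \le i \le N_\pm$. Thus $L$
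  has generators of weights $x_i = \zeta_i/2 - \ell_ib$, where within
  each color $\ell_i = \lambda_i^\pm + (N_\pm - i)\beta$. We obtain
  \begin{equation*}
    T_\lambda = \sum_i\frac{e^{x_i}(e^{1/2} + e^{-1/2})}{1 - e^b}
    - \sum_{i, j}e^{x_i - x_j}\,\frac{1 - e^{\beta b}}{1 - e^b}.
  \end{equation*}
  So the contribution of $\lambda$ is
  $\mathcal V(x)\prod_i\varphi_{\zeta_i}(\ell_i)q^{\ell_i}$ divided by
  its value for $\lambda = \emptyset$. In that value
  $\sum\ell_i = \mu$, the factor $\mathcal V$ has order $2\mu$ in $b$,
  and the product of the $\varphi$ has order $-\mu$. Finally
  $\mathcal V$ is symmetric, and vanishes if two $\ell_i$ of the same
  color differ by less than $\beta$. Summing over all
  $\ell \in \mathbb Z_{\ge 0}^N$ therefore counts each $\lambda$ exactly
  $N_+!\,N_-!$ times.
\end{proof}

\subsection{Substitution}

As in \cite{Io, PP} we use the variable $\epsilon = \sqrt{1 + 4q}$. Let
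$G_k$ be the part of $G$ of degree $k$ in $a, b, m_\pm$. By
admissibility $G_0 = 0$.

\begin{lem}
  \label{lem:poles}
  Proposition~\ref{prop:F} holds. Moreover
  \begin{equation*}
    q\,\partial_qG_1 = \tfrac12(m_+ - m_-)(1 - \epsilon), \qquad
    G_2 = \Lambda\log\epsilon,
  \end{equation*}
  and for $k \ge 3$ the coefficients of
  $\partial_\epsilon\big(G_k - (4\epsilon^3)^{2 - k}F_k\big)$ are
  rational functions of $\epsilon$ with a pole of order at most
  $3k - 6$ at $\epsilon = 0$.
\end{lem}
\begin{proof}
  The series $y_\zeta = \zeta/2 - bq\,\partial_q\log\Phi_\zeta$
  satisfies
  \begin{equation}
    \label{eq:riccati}
    y_\zeta^2 - bq\,\partial_qy_\zeta = \epsilon^2/4.
  \end{equation}
  Solving in powers of $q$ shows that it has no pole at $b = 0$.
  Solving in powers of $b$ then shows that it lies in
  $\QQ[\epsilon^{\pm1}][\![b]\!]$ and starts with $\zeta\epsilon/2$,
  and that the coefficient of $b^0$ in $\log\Phi_\zeta$ is
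  $-\frac12\log\epsilon$.

  Specialize as in Lemma~\ref{lem:lines}. By that lemma
  \begin{equation*}
    P = c(b)\,q^\mu\,\Phi\Big/\prod_i\Phi_{\zeta_i}
  \end{equation*}
  is a differential polynomial in $y_{\pm1}$, so it lies in
  $\QQ[\epsilon^{\pm1}][\![b]\!]$. Since $G_0 = 0$, the quotient
  $\Phi/\prod\Phi_{\zeta_i}$ is $\exp(h(q)/b)$ times a unit of
  $\QQ[\![q, b]\!]$, for some $h \in q\QQ[\![q]\!]$. Its pole order in
  $b$ is bounded, so $h = 0$. Hence $P$ has order exactly $\mu$ in $b$.

  An admissible polynomial of degree at most two is determined by its
  values for $(N_+, N_-) = (1, 0), (0, 1), (1, 1)$. In the last case
  $P = (-1)^\beta\epsilon^{2\beta} + O(b)$. This gives $G_1$ and $G_2$.

  Now put $\epsilon = \eta\sqrt w$ and $b = 4\eta^3t$, so that
  \begin{equation*}
    -bq\,\partial_q = 4\eta t(1 - \eta^2w)\,\partial_w.
  \end{equation*}
  Let $\mathcal A = \QQ[w^{\pm1/2}, \eta][\![t]\!]$. By
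  \eqref{eq:riccati}, $y_\zeta/\eta$ lies in $\mathcal A$. At $\eta = 0$
  it is the solution of $y^2 + 4t\,\partial_wy = w/4$ which starts with
  $\zeta\sqrt w/2$. This solution is $4t\,\partial_w\log I_\zeta$, where
  $I_\zeta$ is the integral $I$ for $N = 1$. Indeed $4t\,\partial_w$
  inserts a factor $x$ in the integral, and inserting $x^2 - w/4$ gives
  zero.

  The shifts $kb$ in $\mathcal V$ are divisible by $\eta^3$. Therefore
  $P' = \eta^{-\beta N(N - 1)}P$ lies in $\mathcal A$, and
  \begin{equation*}
    P'|_{\eta = 0} = \pm I\Big/\prod_iI_{\zeta_i}.
  \end{equation*}
  The right side also has order exactly $\mu$ in $t$, because the
  Gaussian average of an even power of a Vandermonde determinant is not
  zero. So the leading coefficient of $P'$ does not vanish at
  $\eta = 0$. It follows that for $j \ge 1$ the coefficient of $t^j$ in
  $\partial_w\log\Phi$ is rational in $\eta$ and $\sqrt w$ and regular
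  at $\eta = 0$. Its value there is the coefficient of $t^j$ in
  $\partial_w\log\ZZ_{\beta, N_+, N_-}(tw^{-3/2})$.

  This proves the assertion on $G_k$, $k \ge 3$, after evaluation at
  \begin{equation*}
    (a, b, m_+, m_-) = (-\beta, 1, -\beta N_+, -\beta N_-),
  \end{equation*}
  with the value prescribed by Proposition~\ref{prop:F} in place of
  $F_k$. These points are Zariski dense in the hyperplane $b = 1$. So
  each coefficient of a homogeneous polynomial of degree $k$ is a fixed
  rational linear combination of finitely many such values. Hence
  $\partial_\epsilon G_k$ is rational with a pole of order at most
  $3k - 5$. Its coefficient of $\epsilon^{5 - 3k}$ defines a polynomial
  $F_k$ with the prescribed values. It is unique by density and
  admissible because $G_k$ is.
\end{proof}

\subsection{Extremal coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
  Insert $S(q) = \exp\{G(qe^\gamma)\}$ in \eqref{eq:loc}. Only finitely
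  many $G_k$ and finitely many of their derivatives occur. By
  Lemma~\ref{lem:poles} we can continue the identity analytically from
  $\epsilon = 1$ to small $\epsilon > 0$.

  Multiply classes of degree $j$ by $(4\epsilon^3)^j$, and replace $p_i$
  by $-8\epsilon^2(4\epsilon^3)^{-k_i}p_i$. Then $\gamma$ turns into
  $-8\epsilon^2\gamma$, and $1 + 4qe^\gamma$ turns into $\epsilon^2w$
  with
  \begin{equation*}
    w = 1 + 8\gamma + O(\epsilon^2).
  \end{equation*}
  A bracket with a polynomial of degree $k$ acquires the factor
  $(4\epsilon^3)^{k - 2}$, and $\xi_*$ acquires the factor
  $(4\epsilon^3)^{|W|}$. We now let $\epsilon \to 0$.

  For $k \ge 3$ the term of $G_k$ tends to $\{w^{3 - 3k/2}F_k\}$, by
  Lemma~\ref{lem:poles}. The term of $G_2$ is
  $\{\Lambda\}\log\epsilon + \{\frac12\Lambda\log w\}$, where
  \begin{equation*}
    \{\Lambda\} = -\chi(\OO_{\CC_+}) - \chi(\OO_{\CC_-}) - 2|W| = g - 1 - 3|W|.
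  \end{equation*}
  Since $\{G_1(q)\} = 0$ for degree reasons, the terms with $k = 1$ give
  the increment of $G_1 - \frac12(m_+ - m_-)\log q$ between $q$ and
  $qe^\gamma$. The $\epsilon$-derivative of this function is
  $(m_+ - m_-)\epsilon^2/(1 - \epsilon^2)$. So these terms tend to
  $\{\frac1{12}(m_+ - m_-)(w^{3/2} - 1)\}$. The term
  $\{m_+m_-\gamma\}$ tends to $0$, and $c(\NN_\emptyset)$ tends to $1$.
  The scalar factors combine to
  \begin{equation*}
    (-q)^{|W|}(4\epsilon^3)^{|W|}\epsilon^{g - 1 - 3|W|}
    = \epsilon^{g - 1}(1 - \epsilon^2)^{|W|}.
  \end{equation*}

  After division by $\epsilon^{g - 1}$, the coefficient of
  $p_1 \dotsm p_n$ on the right of \eqref{eq:loc} therefore tends to
  \eqref{eq:rel}. On the left, its part of codimension $r$ is a
  polynomial in $q$ times $\epsilon^{3r - g + 1 - \sum(3k_i - 2)}$.
  Under \eqref{eq:range} this tends to zero.
\end{proof}

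\section{Nodes and cusps}
\label{sec:nodal}

\subsection{Markings}

Let $C_1 = C = B/A$ and $C_{i + 1} = (12t^2\partial_t - 4it)C_i$ be the
series of \cite{PP, J1}. Up to a term independent of $w$,
\begin{equation*}
  \log I_{+1} = \frac{w^{3/2}}{12t} - \frac14\log w + \log A(tw^{-3/2}).
\end{equation*}
The identity $B = (12t^2\partial_t + 2t - 1)A$ and induction give
$(-8t\,\partial_w)^i\log I_{+1} = w^{i/2}C_i(tw^{-3/2})$. Hence the
component $u_\zeta$ of $\mathbf F$ satisfies
\begin{equation*}
  u_\zeta|_{w = 1} = -\psi\log A(\zeta\psi), \qquad
  (8\partial_w)^iu_\zeta|_{w = 1} = (-1)^{i - 1}\zeta^i\psi^{1 - i}C_i(\zeta\psi).
\end{equation*}
Let the $\gamma_i$ be classes of sections through smooth points. They
do not meet $W$ or $\Sigma_\pm$, and $\pi_*\prod_{i \in J}\gamma_i$ is
the diagonal class $D_J$. So the terms $u_\zeta$ give the vertex
factors of \cite[Proposition~1]{J1}, with a sign $\zeta$ for each
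insertion.

\subsection{Edge terms}

Let $\ZZ^{\zeta_1\zeta_2}$ be the value of $\ZZ$ at a node whose
branches have colors $\zeta_1, \zeta_2$ and cotangent classes
$\psi_1, \psi_2$. We claim that
\begin{equation}
  \label{eq:node}
  \frac{\ZZ^{\zeta\zeta}}{A(\zeta\psi_1)A(\zeta\psi_2)}
  = -\frac{C(\zeta\psi_1) + C(\zeta\psi_2)}2, \qquad
  \frac{\ZZ^{+-}}{A(\psi_1)A(-\psi_2)}
  = \frac{C(\psi_1) - C(-\psi_2)}{2(\psi_1 + \psi_2)}.
\end{equation}
Apply Theorem~\ref{thm:reduced} to the conics $xy = \lambda z^2$ over
$[\mathbb A^1/(\mathbb C^*)^2]$, inserting any subset of the two
sections at infinity. Evaluate \eqref{eq:bracket} by localization. With
$v_\zeta(t) = (A(\zeta t), \zeta B(\zeta t))$, the four classes
\eqref{eq:rel} are the entries of
\begin{equation*}
  \sum_\zeta\zeta\,\ZZ^{\zeta\zeta}v_\zeta(-\psi_1) \otimes v_\zeta(-\psi_2)
  + (\psi_1 + \psi_2)\sum_\zeta\ZZ^{\zeta, -\zeta}v_\zeta(-\psi_1) \otimes v_{-\zeta}(-\psi_2).
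\end{equation*}
By the theorem this tensor equals its constant term
$-2(e_0 \otimes e_1 + e_1 \otimes e_0)$. The identity
$A(t)B(-t) + A(-t)B(t) = -2$ of \cite{Pi} says that $v_\zeta(t)$ and
$v_{\zeta'}(-t)$ have product $-2\zeta\delta_{\zeta\zeta'}$ for the
hyperbolic form. Pairing with
$v_{\zeta_1}(\psi_1) \otimes v_{\zeta_2}(\psi_2)$ gives
\eqref{eq:node}.

For $M = \Mbar_{g, \mathbf w}$ the components of $\Mt$ correspond to
the colored dual graphs in which every edge joins different colors. The
term $U_0$ assigns to such an edge the second expression in
\eqref{eq:node}. The term $U_\zeta$ is the sum of the boundary divisors
decorated with $-\log\ZZ^{\zeta\zeta}/(\psi_1 + \psi_2)$. By the excess
intersection formula of \cite[Section~6.3.2]{J1}, its exponential is a
sum over graphs with edge factor
$(1 - \ZZ^{\zeta\zeta})/(\psi_1 + \psi_2)$. Each new edge receives in
addition $A(\zeta\psi_1)^{-1}A(\zeta\psi_2)^{-1}$ from the restriction
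of the $\kappa$-classes, and $\zeta$ from $(-1)^{\chi(\OO_{\CC_-})}$.
In all cases the edge term is
\begin{equation*}
  \frac{(\zeta_1 + \zeta_2)A(\zeta_1\psi_1)^{-1}A(\zeta_2\psi_2)^{-1}
    + \zeta_1C(\zeta_1\psi_1) + \zeta_2C(\zeta_2\psi_2)}{2(\psi_1 + \psi_2)}.
\end{equation*}
We have recovered \cite[Proposition~1]{J1}, including the vertex signs
$\zeta(v)^{g(v) - 1 + |S_v|}$, which are displayed in Section~6.3.3 of
that paper.

\subsection{Cusps}

Apply Theorem~\ref{thm:reduced} to the Weierstrass family over
$[\mathbb A^2/\mathbb C^*]$, with and without its section. For
$z(t) = \ZZ(2t, 3t, 6t, 0)$ it gives
$\sum_\zeta z(\zeta t)v_\zeta(-t) = (2, 0)$. Pairing with $v_{+1}(t)$
yields
\begin{equation*}
  \ZZ(2t, 3t, 6t, 0) = -B(t).
\end{equation*}

\section{Non-reduced curves}
\label{sec:surface}

\subsection{Proof of Theorem~\ref{thm:surface}}

Section~\ref{sec:eval} used the geometry of the family only through
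\eqref{eq:loc}, its polynomiality and Proposition~\ref{prop:exp}. We
establish these in the setting of Theorem~\ref{thm:surface}, writing
$|W|$ for the intersection number $\CC_+ \cdot \CC_-$.

Let $Q_d$ parametrize maps $\OO_X \otimes \mathbb C^2 \to L$ with
finite cokernel, where $L$ is a pure sheaf of dimension one on a fiber
of $p$, with Fitting divisor in $M$ and $\chi(L) = d + 1 - g$. Such
maps with fixed Hilbert polynomial form a proper algebraic space over
$M_0$ \cite{Ko}; see also \cite{Lin}. The space $Q_d$ is the truncation
of an open subset of the space of sections of $L^{\oplus2}$ over the
derived stack of sheaves \cite{STV}. Its relative tangent complex is
the cone of
\begin{equation*}
  R\Hom_X(L, L) \to Rp_*L \otimes (\mathbb C^2)^\vee.
\end{equation*}
This map is injective on $H^0$ by purity, and $H^2(L) = 0$. So we
obtain a perfect obstruction theory, of virtual dimension
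$\operatorname{vdim}M + 2d + 1 - g$.

The fixed loci are again the $H_{d_+, d_-}$, by \cite[Appendix~B]{PT},
and $\NN_\pm = Rp_*L_\pm - R\Hom_X(L_\mp, L_\pm)$. They are
quasi-projective, so virtual localization applies \cite{CKL}. By
\eqref{eq:fixedpart}, the fixed obstruction theory has the same K-class
as that of the zero scheme of $\mathbb E$ in
$\Mt \times_{M_0} X^{[d_+]} \times_{M_0} X^{[d_-]}$, where
$E_\pm = \OO_X(\CC_\pm)$. On a quasi-projective scheme the virtual class
depends only on this K-class \cite{Si}. Hence $[H]^{vir}$ pushes
forward to $e(\mathbb E)$ capped with the pull-back of $[\Mt]^{vir}$.

The class $\tau(\gamma) = p_*(\gamma\ch_2(L - \OO_\CC))$ satisfies
\eqref{eq:tau}, with $m_+m_-$ for $[W]$. This gives \eqref{eq:loc}.
Its coefficient of $p_1 \dotsm p_n$ is now a Laurent polynomial in $q$.
That suffices, since the limit is taken at $q = -1/4$.

It remains to compute $S(q)$. Replace $e(\mathbb E)$ by the
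multiplicative class
$\sum_iz^{\operatorname{rk}\mathbb E - i}c_i(\mathbb E)$ and include it
in $\Psi$. Repeat Section~\ref{sec:conn} with $X$ in place of both
$\CC_+$ and $\CC_-$, using the cubes of $\mathbb E$ and of the terms of
\eqref{eq:ambient} for $f_\pm = 0$. Each $\Psi_I^c$ is supported where
all points coincide. The spaces $Y_I$ are now \'etale locally trivial
fibrations over the first point. Choose coordinates as in Step~1 of
Lemma~\ref{lem:univ}; there are no equations to remove. We find that
the push-forward of $\Psi_I^c$ to the common point is the polynomial
$ab\int\Psi_I^c$ computed on $\mathbb A^2$. It is a polynomial in $z$
as well. Setting $z = 0$ gives
$S(q) = \exp\{G(qe^\gamma)\} \cap [\Mt]^{vir}$. \qed

\subsection{Final remarks}

Planarity is used in Lemma~\ref{lem:def} and in the computation of the
normal bundles. We prove nothing for other singularities, nor for
non-reduced curves without an ambient surface.

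We also make no claim of completeness. Already for nodal curves,
Pixton's relations are incomplete in cohomology on $\Mbar_{2,14}$
\cite{CKPPPS}, and a counterexample in Chow in very large genus is
given in the preprint \cite{OAI}.

\end{document}
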